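# The regular cross-polytope is optimal among 2d points: Gaussian maxima, mean width, covering and volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any $2d$ unit vectors $u_i\in\mathbb R^d$ and a standard Gaussian vector $G$, we prove that $\max_i\langle u_i,G\rangle$ is stochastically dominated by $\max_j|G_j|$. Consequently, in every dimension, the regular cross-polytope has the largest mean width among inscribed polytopes with $2d$ vertices, the biorthogonal code is optimal for the Gaussian channel at every signal-to-noise ratio, and the cube solves the isoperimetric problem among polytopes with $2d$ facets. We also prove that the regular cross-polytope has the largest volume and gives the best covering of the sphere by $2d$ equal caps, and that the vertex index of the Euclidean ball is $2d^{3/2}$, as conjectured by Bezdek and Litvak.

## 1. Introduction

### The problem and previous results

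Which $N$ points on the unit sphere of $\mathbb R^d$ have the convex hull of largest mean width [GK, §9.10.2]? This open problem motivates the work of Friedland, Guédon and Souli [FGS] on Gaussian partition functions.

The range $N\le d+1$ was settled in 2026. Mulgund [M1] proved that the regular simplex maximizes mean width and the probability of correct decoding. The paper [FGS] extended this to partition functions. Mulgund [M2] then proved stochastic domination of the Gaussian maximum, and Jin, Li, Tan and Wang [JLTW] proved the corresponding statement for spherical caps.

All of these results optimize over the full set of $N\times N$ correlation matrices. For $N>d+1$ there is a nonconvex rank constraint, and they are no longer sharp. The sharp comparison under a rank constraint is posed in [M2, Problem 7.2].

We solve the case $N=2d$. This is the first case beyond the simplex in which one configuration can have the stochastically largest maximum. Indeed, Zlatanov [Z] showed that for $d+2\le N<2d$ no fixed code is optimal at all signal-to-noise ratios.

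The following was known for $N=2d$.

* The plane is elementary, and the case $d=3$ is due to L. Fejes Tóth [FT].
* For centrally symmetric configurations, the Gaussian comparison is Šidák's inequality [Si] and the volume comparisons are Hadamard's inequality. The symmetric covering problem was solved by Borodachov [Bo].
* The regular cross-polytope has the largest volume among inscribed polytopes of its own combinatorial type [HL].
* It minimizes all completely monotone pair energies [CK], and its decoding error is asymptotically optimal as the signal-to-noise ratio tends to infinity [Z].
* It gives the optimal covering for $d=4$ [DLMZ].

Böröczky and Wintsche [BW] conjectured that for $d<N\le 2d$ the best covering comes from $N-d$ mutually orthogonal regular simplices of nearly equal dimensions. They proved this for $N=d+2$.

Let $B^d$ be the Euclidean unit ball. Its *vertex index* is
$$\operatorname{vein}(B^d)=\inf\Big\{\sum_i|a_i| : B^d\subset\operatorname{conv}\{a_i\}\Big\}.$$
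Bezdek and Litvak [BL] conjectured that it equals $2d^{3/2}$ and proved this for $d=2,3$. Gluskin and Litvak [GL] proved the lower bound $\sqrt3\,d^{3/2}$.

### New results

Throughout, $d\ge2$, $G$ is a standard Gaussian vector in $\mathbb R^d$, and $\Phi$ is the standard normal distribution function. For a list $U=(u_i)$ of vectors, put
$$P_U=\{x:\langle u_i,x\rangle\le1\text{ for all }i\},\qquad Q_U=\operatorname{conv}(\{0\}\cup U).$$
Call $U$ a *cross* if it consists of the $2d$ vectors $\pm e_1,\dots,\pm e_d$ for some orthonormal basis.

**Theorem 1.** *Let $u_1,\dots,u_{2d}\in B^d$. Then for every $t>0$,*
$$\mathbb P\Big(\max_i\langle u_i,G\rangle\le t\Big)\ge(2\Phi(t)-1)^d .$$
*Moreover, $\operatorname{vol}P_U\ge2^d$. Equality for a single $t>0$, or in the volume bound, holds if and only if $U$ is a cross.*

Equivalently, the first inequality holds for the maximum of any centered Gaussian vector in $\mathbb R^{2d}$ with variances at most $1$ and covariance of rank at most $d$.

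**Corollary 2.**

1. *Among convex hulls of $2d$ points of $B^d$, the inscribed regular cross-polytopes are the only maximizers of mean width.*
2. *Among codes of $2d$ equiprobable equal-energy signals in $\mathbb R^d$ with white Gaussian noise, the biorthogonal codes are the only maximizers of the probability of correct decoding, at every positive signal-to-noise ratio.*
3. *Every $d$-polytope $P$ with at most $2d$ facets has surface area at least $2d(\operatorname{vol}P)^{1-1/d}$. Equality holds only for cubes.*

**Theorem 3.** *If $N$ closed caps of angular radius $\rho<\pi/2$ cover $S^{d-1}$, then*
$$\cos\rho\le\frac{\sqrt{N-d}}{d}.$$
*The bound is attained exactly when $k=N-d$ divides $d$ and the centers are the vertices of $k$ mutually orthogonal, origin-centered regular simplices of dimension $d/k$. In particular, crosses are the only optimal covering configurations for $N=2d$. Furthermore,*
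$$\operatorname{vein}(B^d)=2d^{3/2}.$$

This proves the Bezdek–Litvak conjecture, and the Böröczky–Wintsche conjecture whenever $N-d$ divides $d$.

**Theorem 4.** *If $u_1,\dots,u_{2d}\in B^d$, then $\operatorname{vol}Q_U\le2^d/d!$. Equality holds if and only if $U$ is a cross.*

To my knowledge, Theorems 1 and 4 and all parts of Corollary 2 are new for every $d\ge4$, and the covering result for $2d$ caps is new for every $d\ge5$.

### Method

For Theorems 1 and 4 we embed the functional in a one-parameter family and bound the derivative of its optimal value. At an optimizer, the first-order conditions give a matrix identity. A trace inequality then reduces the derivative bound to a sharp inequality in one dimension. Theorem 3 follows from a related matrix identity that holds for every polytope.

Bounding a derivative only at optimizers is the strategy of [M2]. There the bound rests on a positive semidefinite stress matrix, which the rank-constrained problem does not supply. Centering by an exponential tilt is taken from [M1] and [FGS]. The first-order condition in Section 3 is a weighted form of Lindelöf's classical condition on facet centroids, and the trace step is a form of Welch's bound [We].

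## 2. Preliminaries

It suffices to prove Theorems 1 and 4 for unit vectors. To see this, normalize the nonzero $u_i$ and replace zero vectors by arbitrary unit vectors. The new list $U'$ satisfies $P_{U'}\subset P_U$ and $Q_{U'}\supset Q_U$, so the inequalities for $U'$ imply those for $U$.

If equality holds for $U$, then $U'$ is a cross, and the relevant nested convex sets have equal finite measure and so coincide. Since $P_U$ and $Q_U$ are polar to each other, in either case $Q_U=Q_{U'}$. The $2d$ vertices of this polytope must be the $u_i$. From now on the $u_i$ are unit vectors.

**Lemma 5.** *Let $u_1,\dots,u_n\in S^{d-1}$ with $n\le2d$, and let $p_i\ge0$, not all zero. Let $\kappa\ge0$, $a>0$, $b\in\mathbb R$, and let $C$ be a symmetric matrix. Suppose that*
$$\sum_ip_iu_iu_i^T=I-\kappa C,\qquad \langle Cu_i,u_i\rangle\ge ap_i-b\quad(1\le i\le n).\tag{1}$$
*Then $\sigma=\operatorname{tr}C/d$ satisfies*
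$$\sigma\ge\frac{a-2b}{2+\kappa a}.$$
*If equality holds, then $n=2d$, every inequality in (1) is an equality, and $\sum_iu_iu_i^T=2I$.*

*Proof.* Taking traces gives $S:=\sum_ip_i=d(1-\kappa\sigma)$. Since $\operatorname{tr}C^2\ge d\sigma^2$,
$$S\sigma\ge\operatorname{tr}\big((I-\kappa C)C\big)=\sum_ip_i\langle Cu_i,u_i\rangle\ge a\sum_ip_i^2-bS\ge\frac{aS^2}{2d}-bS.$$
Dividing by $S$ gives $\sigma\ge a(1-\kappa\sigma)/2-b$, which is the claim.

Equality in the last step forces $n=2d$ and all $p_i$ equal. Equality in the middle step then forces equality in (1). Equality in the first step forces $\kappa C$ to be scalar, so $\sum_iu_iu_i^T$ is scalar, with trace $2d$. ∎

We also use the standard fact that a continuous function whose upper right Dini derivative is everywhere nonpositive is nonincreasing.

## 3. Gaussian maxima

Fix $\kappa\ge0$ and put $d\nu(s)=e^{-\kappa s^2/2}ds$.

### A one-dimensional inequality

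**Lemma 6.** *Let $w:\mathbb R\to[0,\infty)$ be log-concave, with $w(1)>0$ and $w=0$ on $(1,\infty)$. Assume that $0<\int(1+s^2)w\,d\nu<\infty$ and $\int sw\,d\nu=0$. Then*
$$\int s^2w\,d\nu\ge w(1)\int_{-1}^1s^2\,d\nu .$$
*Equality holds only if $w=w(1)\mathbf 1_{[-1,1]}$ almost everywhere.*

*Proof.* Write $\ell_\eta(s)=e^{\eta(1-s)}$.

*Step 1: truncated exponentials.* For $b>0$, the function $\eta\mapsto\int_{-b}^1se^{-\eta s}d\nu$ has negative derivative and maps onto $\mathbb R$. Hence there is a unique $\eta=\eta(b)$ with
$$\int_{-b}^1s\,\ell_\eta\,d\nu=0.\tag{2}$$
It is a $C^1$ function of $b$, and $\eta(1)=0$. Put
$$J(b)=\int_{-b}^1s^2\ell_{\eta(b)}\,d\nu .$$
We show that $J$ is strictly decreasing on $(0,1]$ and strictly increasing on $[1,\infty)$.

Let $q=\ell_\eta(-b)e^{-\kappa b^2/2}$. By (2), $\int_{-b}^1s(1-s)\ell_\eta\,d\nu=-J$. Differentiating (2) therefore gives $\eta'=-bq/J<0$. Consequently
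$$J'(b)=b^2q+\eta'\int_{-b}^1s^2(1-s)\ell_\eta\,d\nu=\eta'\int_{-b}^1s(s+b)(1-s)\ell_\eta\,d\nu.\tag{3}$$

Put $c=(1-b)/2$ and $r=(1+b)/2$. Under the probability measure proportional to $\ell_\eta\,d\nu$ on $[-b,1]$, the variable $Y=s-c$ has density proportional to $e^{-\xi y-\kappa y^2/2}$ on $[-r,r]$. Here $\xi=\eta+\kappa c$ has the sign of $1-b$.

We have $s=Y-\mathbb EY$ and $(s+b)(1-s)=r^2-Y^2$. Thus the last integral in (3) is a positive multiple of
$$-\operatorname{Cov}(Y,Y^2)=\operatorname{Cov}\big(|Y|\tanh(\xi|Y|),\,Y^2\big),$$
where we conditioned on $|Y|$. Two strictly increasing functions of $|Y|$ have positive covariance, so this expression has the sign of $\xi$. Hence $J'(b)$ has the sign of $b-1$, as claimed.

*Step 2: comparison.* Normalize $w(1)=1$. Centering and log-concavity give $w(0)>0$, say $w(0)=e^\alpha$. The functions $w$ and $\ell_\alpha$ agree at $0$ and $1$. By log-concavity,
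$$w\ge\ell_\alpha\text{ on }[0,1],\qquad w\le\ell_\alpha\text{ on }(-\infty,0].\tag{4}$$
The function $m(b)=\int_{-b}^1s\ell_\alpha\,d\nu$ is strictly decreasing for $b\ge0$, and $m(0)>0$. By (4), $m(\infty)\le\int sw\,d\nu=0$.

Suppose $m(\infty)<0$. Then $m(b)=0$ for some finite $b$, so $\alpha=\eta(b)$. Let $v=\ell_\alpha\mathbf 1_{[-b,1]}$. By (4),
$$s(s+b)\big(w(s)-v(s)\big)\ge0\qquad\text{for all }s.$$
Both $w$ and $v$ are centered, so integration gives $\int s^2w\,d\nu\ge J(b)\ge J(1)$. Equality forces $w=v$ almost everywhere, $b=1$ and $\alpha=0$.

Suppose instead that $m(\infty)=0$. Then (4) forces $w=\ell_\alpha$ almost everywhere on $(-\infty,1]$. Since $m(b)>0$ for finite $b$, we have $\eta(b)>\alpha$. So $\eta(b)$ decreases to a finite limit $\eta_\infty$ as $b\to\infty$.

For $b\ge2$ and $s\le1$ we have $\ell_{\eta(b)}\le\ell_{\eta(2)}$, and $\eta(2)<0$. Dominated convergence in (2) gives $\int_{-\infty}^1se^{-\eta_\infty s}d\nu=0$, so $\eta_\infty=\alpha$ by strict monotonicity in the exponent. By dominated convergence again,
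$$\int s^2w\,d\nu=\lim_{b\to\infty}J(b)>J(1).\qquad∎$$

### The second moment at a minimizer

For $U\in(S^{d-1})^{2d}$ and $\theta\in\mathbb R^d$, define
$$F(U,\theta,\kappa)=\int_{P_U}e^{\langle\theta,x\rangle-\kappa|x|^2/2}\,dx .$$
For a cross and $\theta=0$ this equals $F_0(\kappa)=\nu([-1,1])^d$. We have
$$(\log F_0)'(\kappa)=-\frac d2\sigma_0(\kappa),\qquad \sigma_0(\kappa)=\frac{\int_{-1}^1s^2\,d\nu}{\nu([-1,1])}.$$

**Proposition 7.** *Let $\kappa\ge0$, and suppose $(U,\theta)$ minimizes $F(\cdot,\cdot,\kappa)$. If $\kappa=0$, assume that $P_U$ is bounded. Put $f(x)=e^{\langle\theta,x\rangle-\kappa|x|^2/2}/F(U,\theta,\kappa)$. Then*
$$\int_{P_U}|x|^2f\,dx\ge d\,\sigma_0(\kappa),$$
*and equality implies that $U$ is a cross.*

*Proof.* Let $u_1,\dots,u_n$ be the distinct vectors of $U$, and write $P=P_U$. Since $\langle u_j,u_i\rangle<1$ for $j\ne i$, the set $P_i=P\cap\{\langle u_i,x\rangle=1\}$ is a facet. Put
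$$p_i=\int_{P_i}f>0,\qquad C=\int_Pxx^Tf\,dx.$$
Minimality in $\theta$ gives $\int_Pxf\,dx=0$.

Next fix $i$ and $v\perp u_i$, and replace every copy of $u_i$ by $(u_i+\varepsilon v)/|u_i+\varepsilon v|$. In coordinates $x=y+su_i$ with $y\perp u_i$, the constraint becomes
$$s\le\sqrt{1+\varepsilon^2|v|^2}-\varepsilon\langle v,y\rangle .$$
For almost every $y$, the point $y+u_i$ lies on none of the other bounding hyperplanes. Integrating first in $s$, we find that the derivative of $\log F$ at $\varepsilon=0$ is $-\int_{P_i}\langle v,x\rangle f$. Dominated convergence applies by Gaussian decay if $\kappa>0$, and because nearby polytopes are uniformly bounded if $\kappa=0$.

This derivative vanishes for every $v\perp u_i$. Since $\langle u_i,x\rangle=1$ on $P_i$, we obtain $\int_{P_i}xf=p_iu_i$. The divergence theorem now gives
$$\sum_ip_iu_iu_i^T=\int_P\big(fI+(\nabla f)x^T\big)\,dx=I-\kappa C,$$
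where the term involving $\theta$ vanishes by centering.

Under the density $f\mathbf 1_P$, the law of $\langle u_i,x\rangle$ is $w_i\,d\nu$, where
$$w_i(s)=\frac1{F(U,\theta,\kappa)}\int_{u_i^\perp}\mathbf 1_P(y+su_i)\,e^{\langle\theta,y+su_i\rangle-\kappa|y|^2/2}\,dy.$$
By Prékopa's theorem [Pr], marginals of log-concave functions are log-concave, so $w_i$ is log-concave. It vanishes on $(1,\infty)$, it is centered, and $w_i(1)=e^{\kappa/2}p_i$. Lemma 6 gives
$$\langle Cu_i,u_i\rangle\ge ap_i,\qquad a=e^{\kappa/2}\int_{-1}^1s^2\,d\nu .$$
Integration by parts gives $\nu([-1,1])=2e^{-\kappa/2}+\kappa\int_{-1}^1s^2d\nu$. Hence $a/(2+\kappa a)=\sigma_0(\kappa)$, and Lemma 5 with $b=0$ proves the inequality.

Suppose equality holds. By Lemmas 5 and 6, $n=2d$, $\sum_iu_iu_i^T=2I$, and $\langle u_i,x\rangle\ge-1$ on $P$ for each $i$. Thus $-u_i$ is a boundary point of $P$. So $\langle u_j,-u_i\rangle=1$ for some $j$, that is, $u_j=-u_i$. Therefore $U=\{\pm v_1,\dots,\pm v_d\}$ with $\sum_jv_jv_j^T=I$, and the $v_j$ are orthonormal. ∎

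### Proof of Theorem 1

We prove the stronger statement
$$F(U,\theta,\kappa)\ge F_0(\kappa)\qquad\text{for all }U,\ \theta\text{ and }\kappa\ge0.\tag{5}$$
Taking $\theta=0$ and $\kappa=t^2$ and rescaling gives the Gaussian inequality. Taking $\theta=0$ and $\kappa=0$ gives the volume inequality.

For $\kappa>0$ the function $F$ is continuous. Since $B^d\subset P_U$,
$$F(U,\theta,\kappa)\ge\int_{B^d}\cosh\langle\theta,x\rangle\;e^{-\kappa|x|^2/2}\,dx.\tag{6}$$
The right side tends to infinity with $|\theta|$, locally uniformly in $\kappa$. Hence the minimum in
$$D(\kappa)=\min_{U,\theta}\log F(U,\theta,\kappa)-\log F_0(\kappa)$$
is attained, and $D$ is continuous on $(0,\infty)$. By (6) and $F_0\le(2\pi/\kappa)^{d/2}$, we have $D(\kappa)\ge\log\mathbb P(|G|^2\le\kappa)$. So $\liminf_{\kappa\to\infty}D(\kappa)\ge0$.

Fix $\kappa_0>0$ and a minimizer $(U,\theta)$ at $\kappa_0$. The function $\log F(U,\theta,\kappa)-\log F_0(\kappa)$ lies above $D$ and equals it at $\kappa_0$. By Proposition 7, its derivative there is
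$$\frac12\Big(d\,\sigma_0(\kappa_0)-\int_{P_U}|x|^2f\,dx\Big)\le0.\tag{7}$$
Thus the upper right derivative of $D$ is everywhere nonpositive. So $D$ is nonincreasing, and hence $D\ge0$. This proves (5) for $\kappa>0$, and monotone convergence gives the case $\kappa=0$.

Finally, suppose $F(U,0,\kappa_0)=F_0(\kappa_0)$ for some $\kappa_0\ge0$. By (5), $(U,0)$ is a minimizer. If $\kappa_0=0$, then $P_U$ has finite volume and is therefore bounded. By (5) again, the right derivative of $\log F(U,0,\kappa)-\log F_0(\kappa)$ at $\kappa_0$ is nonnegative. This derivative is the left side of (7), so equality holds in Proposition 7 and $U$ is a cross. The converse is clear. ∎

### Proof of Corollary 2

Let $M_U=\max_i\langle u_i,G\rangle$ and $M_0=\max_j|G_j|$, and suppose $U$ is not a cross. Then $\mathbb P(M_U>t)<\mathbb P(M_0>t)$ for all $t>0$, while $\mathbb P(M_0>t)=1$ for $t\le0$. Hence
$$\mathbb EM_U<\mathbb EM_0,\qquad \mathbb Ee^{\lambda M_U}<\mathbb Ee^{\lambda M_0}\quad(\lambda>0).$$
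The mean width of $\operatorname{conv}U$ is $2\,\mathbb EM_U/\mathbb E|G|$, which proves part 1.

For signals $\lambda u_i$ with $|u_i|=1$, maximum-likelihood decoding succeeds with probability
$$\frac1{2d}\int\max_i\frac{e^{-|y-\lambda u_i|^2/2}}{(2\pi)^{d/2}}\,dy=\frac{e^{-\lambda^2/2}}{2d}\,\mathbb Ee^{\lambda M_U}.$$
This proves part 2.

For part 3, let $U$ list the outer unit facet normals of $P$, with repetitions if necessary. The support function of $P_U$ equals $1$ at each $u_i$. Minkowski's mixed volume inequality [Sc, Theorem 7.2.1] and Theorem 1 give
$$\operatorname{area}(\partial P)=d\,V(P,\dots,P,P_U)\ge d(\operatorname{vol}P)^{1-1/d}(\operatorname{vol}P_U)^{1/d}\ge2d(\operatorname{vol}P)^{1-1/d}.$$
Equality forces $P$ to be homothetic to $P_U$, and $P_U$ to be a cube. ∎

## 4. Covering and the vertex index

Let $Q=\operatorname{conv}\{a_1,\dots,a_N\}$ contain $0$ in its interior. For each facet $E$, let $x_E$ be the vector with $\langle x_E,\cdot\rangle=1$ on $E$. Thus $1/|x_E|$ is the distance from $0$ to the hyperplane of $E$. Define a random vector $X_Q$ by
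$$\mathbb P(X_Q=x_E)=\frac{\operatorname{vol}\operatorname{conv}(\{0\}\cup E)}{\operatorname{vol}Q}.$$
These weights are the Wachspress–Warren coordinates of the origin in the polar polytope [Wa].

**Proposition 8.** *We have*
$$\mathbb E|X_Q|^2\sum_i|a_i|^2\ge\frac{Nd^2}{N-d},\qquad \mathbb E|X_Q|^2\Big(\sum_i|a_i|\Big)^2\ge4d^3.$$
*If the $a_i$ are unit vectors and the first inequality is an equality, then they are the vertices of $k=N-d$ mutually orthogonal, origin-centered regular simplices of dimension $d/k$.*

*Proof.* Assign to each vertex of $Q$ one index $i$ for which it equals $a_i$. Triangulate every facet without adding vertices. Choose one of the resulting simplices at random, with probability proportional to the volume of its cone from the origin. Let $\xi\in\{0,1\}^N$ be the indicator vector of its $d$ vertices, and let $X=x_E$ for the facet $E$ containing it. Then $X$ has the law of $X_Q$.

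The chosen simplex has outer unit normal $X/|X|$ and centroid $\frac1d\sum_i\xi_ia_i$. Its area is $d|X|$ times the volume of its cone. With $n$ the outer unit normal, the divergence theorem gives $\int_{\partial Q}n=0$ and $\int_{\partial Q}n\,z^T=(\operatorname{vol}Q)I$. These identities read
$$\mathbb EX=0,\qquad \mathbb E\Big[X\Big(\sum_i\xi_ia_i\Big)^T\Big]=I.\tag{8}$$

Put $\pi_i=\mathbb E\xi_i$, so that $\sum_i\pi_i=d$. Given weights $\delta_i>0$, let $A$ be the $N\times d$ matrix with rows $a_i^T/\sqrt{\delta_i}$, and let $\zeta_i=\sqrt{\delta_i}\,(\xi_i-\pi_i)$. By (8), $\mathbb E[X\zeta^T]A=I$.

The matrix $M=A^TA$ is positive definite, and $AM^{-1/2}$ is an isometry from $\mathbb R^d$ into $\mathbb R^N$. Jensen's inequality for the eigenvalues of $M$ and the Cauchy–Schwarz inequality give
$$\frac{d^{3/2}}{\sqrt{\operatorname{tr}M}}\le\operatorname{tr}M^{-1/2}=\mathbb E\langle AM^{-1/2}X,\zeta\rangle\le\sqrt{\mathbb E|X|^2\,\mathbb E|\zeta|^2}.\tag{9}$$
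Therefore
$$d^3\le\mathbb E|X|^2\;\sum_i\frac{|a_i|^2}{\delta_i}\;\sum_i\delta_i\pi_i(1-\pi_i).$$
For the first inequality, take $\delta_i=1$ and use $\sum_i\pi_i(1-\pi_i)\le d(N-d)/N$. For the second, discard zero vectors, take $\delta_i=|a_i|$, and use $\pi_i(1-\pi_i)\le1/4$.

Now suppose that $|a_i|=1$ and that equality holds in the first inequality. Then $\pi_i=d/N$ for all $i$, and both inequalities in (9) are equalities. So $M=(N/d)I$, and for some constant $c>0$,
$$AX=c\big(\xi-(d/N)\mathbf 1\big)$$
for every simplex of the triangulation. In particular $X$ determines $\xi$, so every facet is a single simplex.

For adjacent facets $E,E'$ we get $A(x_E-x_{E'})=c(\mathbf e_i-\mathbf e_j)$ for some $i,j$, where the $\mathbf e_i$ are the coordinate vectors of $\mathbb R^N$. The facet graph is connected, and the points $x_E$ affinely span $\mathbb R^d$. Hence the range $L$ of $A$ is spanned by vectors of the form $\mathbf e_i-\mathbf e_j$.

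Declare $i\sim j$ if $\mathbf e_i-\mathbf e_j\in L$. Then $L$ is the space of vectors with sum zero on every equivalence class. The Gram matrix $AA^T$ is $N/d$ times the orthogonal projection onto $L$. It is therefore block diagonal, and on a class of size $m$ it equals $\frac Nd\big(I-\frac1m\mathbf 1\mathbf 1^T\big)$. Its diagonal entries are $1$, so $m=N/k=d/k+1$. This is the asserted configuration. ∎

**Proof of Theorem 3.** Caps of radius $\rho$ centered at unit vectors $a_i$ cover the sphere exactly when $Q\supset(\cos\rho)B^d$. In that case $|X_Q|\le1/\cos\rho$. The first inequality of Proposition 8 gives the bound, and its equality statement gives the necessity of the stated configuration.

Conversely, for that configuration the polar of $Q$ is an orthogonal product of $k$ regular simplices of circumradius $d/k$. All its vertices have norm $d/\sqrt k$, so the bound is attained.

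If $Q\supset B^d$, then $|X_Q|\le1$, and the second inequality gives $\sum_i|a_i|\ge2d^{3/2}$. The points $\pm\sqrt d\,e_j$ attain this value. ∎

## 5. Volume

We apply the method of Section 3 to a Moreau regularization of the gauge of $Q_U$. For $\kappa>0$ and $U\in(S^{d-1})^{2d}$, define
$$H(g)=H_{U,\kappa}(g)=\max_{x\in P_U}\Big(\langle g,x\rangle-\frac\kappa2|x|^2\Big),\qquad Z(U,\kappa)=\int_{\mathbb R^d}e^{-H(g)}\,dg.$$
The maximizer $x=x(g)$ is the nearest point of $P_U$ to $g/\kappa$. Thus $H$ is convex and $C^1$, and $\nabla H=x$ is $(1/\kappa)$-Lipschitz.

The point $x\in P_U$ is characterized by the existence of multipliers with
$$g=\kappa x+\sum_i\lambda_iu_i,\qquad\lambda_i\ge0,\qquad\lambda_i\big(1-\langle u_i,x\rangle\big)=0.\tag{10}$$
Fix a Borel choice of $\lambda=\lambda(g)$, for example the one of least Euclidean norm. For arbitrary $\mu_i\ge0$, adding $\sum_i\mu_i(1-\langle u_i,x\rangle)$ inside the maximum and then dropping the constraint gives
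$$H(g)\le\sum_i\mu_i+\frac1{2\kappa}\Big|g-\sum_i\mu_iu_i\Big|^2.\tag{11}$$
Equality holds for $\mu=\lambda(g)$.

Since $B^d\subset P_U$, we have $H(g)\ge|g|-\kappa/2$. Also $|x|\le|g|/\kappa$ and $\sum_i\lambda_i=\langle g,x\rangle-\kappa|x|^2\le|g|^2/\kappa$. These bounds justify all integrations below.

The value $H_{U,\kappa}(g)$ is continuous in $(U,\kappa)$, because $x\in P_U$ implies $x/(1+|x|\max_i|u_i-u_i'|)\in P_{U'}$. Hence $Z$ is continuous.

For a cross, $Z=z(\kappa)^d$, where
$$h_0(s)=\begin{cases}s^2/(2\kappa),&|s|\le\kappa,\\ |s|-\kappa/2,&|s|>\kappa,\end{cases}\qquad z(\kappa)=\int_{\mathbb R}e^{-h_0}\,ds.$$
As $\kappa\downarrow0$, $z(\kappa)=2+\kappa+O(\kappa^2)$. Since $\partial_\kappa h_0=-(h_0')^2/2$,
$$(\log z)'(\kappa)=\frac12\sigma_1(\kappa),\qquad \sigma_1(\kappa)=\frac1{z(\kappa)}\int(h_0')^2e^{-h_0}\,ds.$$

**Lemma 9.** *Let $h:\mathbb R\to\mathbb R$ be convex and $C^1$, with $h(s)\to\infty$ as $|s|\to\infty$. Suppose that $h'\le1$ and that $h'$ is $(1/\kappa)$-Lipschitz. Put $s_*=\inf\{s:h'(s)=1\}\in(-\infty,\infty]$. Then*
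$$\int\big(1+(h')^2\big)e^{-h}\,ds\ge a_1\int(s-s_*)_+\,e^{-h}\,ds,$$
*where*
$$a_1=e^{\kappa/2}\Big(4+2\kappa\int_0^1(1-y)^2e^{-\kappa y^2/2}\,dy\Big).$$
*Equality holds for $h=h_0$.*

*Proof.* Normalize $\min h=0$. The Lipschitz bound gives
$$0\le h\big(s-\kappa h'(s)\big)\le h(s)-\kappa h'(s)^2/2,$$
so $|h'|\le\sqrt{2h/\kappa}$.

We may assume $s_*<\infty$. Then $h'=1$ on $[s_*,\infty)$, and
$$\int(s-s_*)_+\,e^{-h}\,ds=e^{-h(s_*)}\le e^{-\kappa/2}.$$
On the other side, $\int|h'|e^{-h}\,ds=2$, so
$$\int\big(1+(h')^2\big)e^{-h}\,ds=4+\int(1-|h'|)^2e^{-h}\,ds.$$
On each of the two half-lines where $h>0$, substitute $h(s)=\kappa y^2/2$ and keep only $0<y<1$. There $|h'|\le y$, and $v\mapsto(1-v)^2/v$ is decreasing on $(0,1]$. So each half-line contributes at least
$$\int_0^1\frac{(1-y)^2}{y}\,e^{-\kappa y^2/2}\,\kappa y\,dy.$$
This proves the inequality. Every step is an equality for $h_0$. ∎

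The constant $a_1$ is related to $\sigma_1$ as follows. Put $p=e^{-\kappa/2}/z$. The equality case of Lemma 9 says $1+\sigma_1=a_1p$, and the identity $\int sh_0'e^{-h_0}ds=z$ says $\kappa\sigma_1+2p=1$. Therefore
$$\sigma_1=\frac{a_1-2}{2+\kappa a_1}.\tag{12}$$

**Proposition 10.** *For all $U\in(S^{d-1})^{2d}$ and $\kappa>0$, we have $Z(U,\kappa)\le z(\kappa)^d$.*

*Proof.* Fix $\kappa$, let $U$ maximize $Z(\cdot,\kappa)$, and let $g$ have density $e^{-H}/Z$. Put $C=\mathbb E[xx^T]$ and $p_i=\mathbb E\lambda_i$. The $p_i$ are not all zero, because $\lambda\ne0$ outside $\kappa P_U$. We verify the two hypotheses (1).

*The matrix identity.* Replace $u_i$ by a unit vector $u_i+\delta$, obtaining $U'$. By (11) for $U'$ with $\mu=\lambda(g)$,
$$H_{U',\kappa}\le H_{U,\kappa}-\lambda_i\langle x,\delta\rangle+\frac{\lambda_i^2|\delta|^2}{2\kappa}.$$
Maximality and Jensen's inequality give
$$0\ge\log\frac{Z(U',\kappa)}{Z(U,\kappa)}\ge\langle\mathbb E[\lambda_ix],\delta\rangle-O(|\delta|^2).$$
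So $\mathbb E[\lambda_ix]$ is parallel to $u_i$, and by (10) it equals $p_iu_i$. Integration by parts and (10) then give
$$I=\mathbb E[g\,(\nabla H)^T]=\kappa C+\sum_ip_iu_iu_i^T.$$

*The directional inequality.* Fix $i$ and $y\perp u_i$, and put $h(s)=H(y+su_i)$. Then $h'=\langle u_i,x\rangle\le1$, and $h$ satisfies the hypotheses of Lemma 9.

If $\lambda_i>0$ at $g=y+su_i$, then (10) shows that $x(g-\lambda_iu_i)=x(g)$. So $h'(s-\lambda_i)=1$. It follows that $\lambda_i\le(s-s_*)_+$ along the whole line. Applying Lemma 9 and integrating over $y$ gives
$$1+\langle Cu_i,u_i\rangle\ge a_1p_i.$$
By Lemma 5 with $b=1$, and by (12),
$$\mathbb E|x|^2\ge d\,\sigma_1(\kappa).\tag{13}$$

*Monotonicity.* For $\kappa'>\kappa$, (11) with $\mu=\lambda(g)$ gives
$$H_{U,\kappa'}\le H_{U,\kappa}-\frac{\kappa(\kappa'-\kappa)}{2\kappa'}|x|^2.$$
By Jensen's inequality and (13),
$$\log Z(U,\kappa')-\log Z(U,\kappa)\ge\frac{\kappa(\kappa'-\kappa)}{2\kappa'}\,d\,\sigma_1(\kappa).$$
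Thus the continuous function
$$D_1(\kappa)=d\log z(\kappa)-\max_U\log Z(U,\kappa)$$
has nonpositive upper right derivative everywhere, and so is nonincreasing.

Finally, $z(\kappa)\ge\sqrt{2\pi\kappa}$. On the other hand, $B^d\subset P_U$ and a change of variables give
$$\kappa^{-d/2}Z(U,\kappa)\le\int\exp\Big(-\max_{|y|\le\sqrt\kappa}\big(\langle g,y\rangle-|y|^2/2\big)\Big)\,dg,$$
and the right side tends to $(2\pi)^{d/2}$ as $\kappa\to\infty$. Hence $\liminf_{\kappa\to\infty}D_1\ge0$, and therefore $D_1\ge0$. ∎

### Proof of Theorem 4

Let $Q=Q_U$. Its gauge is
$$\|g\|_Q=\inf\Big\{\sum_i\mu_i:\mu_i\ge0,\ \sum_i\mu_iu_i=g\Big\}\in[0,\infty].$$
By (11), $H_{U,\kappa}\le\|\cdot\|_Q$. Therefore
$$d!\operatorname{vol}Q=\int e^{-\|g\|_Q}\,dg\le Z(U,\kappa)\le z(\kappa)^d.$$
Letting $\kappa\downarrow0$ proves the inequality. A cross attains it.

Suppose now that $d!\operatorname{vol}Q=2^d$. Then
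$$\int\big(e^{-H_{U,\kappa}(g)}-e^{-\|g\|_Q}\big)\,dg\le z(\kappa)^d-2^d=2^{d-1}d\,\kappa+O(\kappa^2),\tag{14}$$
and the integrand is nonnegative.

We first show that $0$ is interior to $Q$. Otherwise $0$ lies in a facet $E$, with outer unit normal $n$. For $g=y+rn$ with $y\in E$ and $r>0$, we have $\|g\|_Q=\infty$, whereas (11) gives $H_{U,\kappa}(g)\le1+r^2/(2\kappa)$. The left side of (14) is then at least a positive multiple of $\sqrt\kappa$, a contradiction.

So Section 4 applies to $Q=\operatorname{conv}U$. Almost every $g$ lies in the interior of the cone over some facet $E$. For small $\kappa$, the point $g-\kappa x_E$ lies in the same cone. By (10), $x(g)=x_E$, and thus
$$H_{U,\kappa}(g)=\|g\|_Q-\kappa|x_E|^2/2.$$
The integral of $e^{-\|g\|_Q}$ over this cone is $2^d\,\mathbb P(X_Q=x_E)$. Dividing (14) by $\kappa$ and applying Fatou's lemma gives $\mathbb E|X_Q|^2\le d$.

This forces equality in the first inequality of Proposition 8 with $N=2d$. Hence $U$ is a cross. ∎

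## 6. What remains open

The arguments above do not give the analogue for $2d$ points of the finite-temperature comparison in [FGS]. Nor do they give the comparison of unions of $2d$ caps at every radius, which would be the analogue of [JLTW]. Theorem 3 is not sharp when $N-d$ does not divide $d$, so it leaves those cases of the Böröczky–Wintsche conjecture unsettled.

## References

[BL] K. Bezdek and A. E. Litvak, On the vertex index of convex bodies, *Adv. Math.* 215 (2007).

[Bo] S. Borodachov, Optimal antipodal configuration of $2d$ points on a sphere in $\mathbb R^d$ for covering, arXiv preprint (2022).

[BW] K. Böröczky Jr. and G. Wintsche, Covering the sphere by equal spherical balls, in *Discrete and Computational Geometry: The Goodman–Pollack Festschrift*, Springer, 2003.

[CK] H. Cohn and A. Kumar, Universally optimal distribution of points on spheres, *J. Amer. Math. Soc.* 20 (2007).

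[DLMZ] L. Dalla, D. G. Larman, P. Mani-Levitska and C. Zong, The blocking numbers of convex bodies, *Discrete Comput. Geom.* 24 (2000).

[FGS] O. Friedland, O. Guédon and F. Souli, On partition functions of Gaussian random variables, arXiv preprint (September 2026).

[FT] L. Fejes Tóth, *Regular Figures*, Pergamon, 1964.

[GK] P. Gritzmann and V. Klee, On the complexity of some basic problems in computational convexity II: Volume and mixed volumes, in *Polytopes: Abstract, Convex and Computational*, Kluwer, 1994.

[GL] E. D. Gluskin and A. E. Litvak, Asymmetry of convex polytopes and vertex index of symmetric convex bodies, *Discrete Comput. Geom.* 40 (2008).

[HL] Á. G. Horváth and Z. Lángi, Maximum volume polytopes inscribed in the unit sphere, arXiv:1402.6496.

[JLTW] J. Jin, J. Li, H. Tan and J. Wang, A proof and some consequences of the spherical cap conjecture, arXiv:2612.06442.

[M1] A. Mulgund, Stochastic domination of Gaussian maxima: a resolution of the Weak Simplex Conjecture, arXiv:2607.14087.

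[M2] A. Mulgund, Stochastic domination of Gaussian maxima by the regular simplex, arXiv:2609.28452.

[Pr] A. Prékopa, On logarithmic concave measures and functions, *Acta Sci. Math. (Szeged)* 34 (1973).

[Sc] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.

[Si] Z. Šidák, Rectangular confidence regions for the means of multivariate normal distributions, *J. Amer. Statist. Assoc.* 62 (1967).

[Wa] J. Warren, Barycentric coordinates for convex polytopes, *Adv. Comput. Math.* 6 (1996).

[We] L. R. Welch, Lower bounds on the maximum cross correlation of signals, *IEEE Trans. Inform. Theory* 20 (1974).

[Z] N. Zlatanov, Beyond minimum distance: the optimal leading coefficient in the high-SNR error-probability expansion for AWGN spherical codes, arXiv:2608.25805.
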